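# Family Floer SYZ duality for Hitchin systems of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the quantum-corrected SYZ mirror of the Hitchin fibration in every rank. For the smooth moduli spaces of $GL_n$- and $SL_n$-Higgs bundles, the Berkovich analytification of the Langlands dual character variety fibers continuously and properly over the Hitchin base. This fibration has the same singular locus and integral affine structure as the Hitchin fibration, and its smooth part is the family Floer mirror glued from holomorphic disks. No formula for the walls is needed. The main tool is a rigidity theorem: all quantum corrections are determined by those of small energy near the generic singular fibers.

## 1. Introduction

The Strominger–Yau–Zaslow conjecture [SYZ] explains mirror symmetry as a duality of torus fibrations, corrected by holomorphic disks. Yuan [Y1] has made the correction precise. Family Floer theory attaches to the smooth part of a Lagrangian fibration a Berkovich analytic space over the Novikov field $\Lambda=\mathbb C((T^{\mathbb R}))$. This space is defined by an abstract gluing, so the problem is to recognize it and to supply its singular fibers.

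This has been done for several local models [Y3], for the $A_n$-smoothing [Y2], and for $Gr(2,4)$ [YY]. In these examples the gluing can be written down. In [Y2], for instance, a circle symmetry keeps the walls parallel and finite in number.

Hitchin systems are a central test of the SYZ picture, because there mirror symmetry should be Langlands duality. Hausel–Thaddeus [HT] and Donagi–Pantev [DP] proved that the general Hitchin fibers of dual groups are dual tori. That statement does not involve holomorphic disks. Kontsevich and Soibelman [KS2] proposed that wall-crossing on the Hitchin base should reconstruct the character variety itself. Here the walls scatter and are expected to be dense, and no explicit description of them is available in general. We prove that the gluing by holomorphic disks nevertheless produces the dual character variety.

### 1.1 Main result

We recall Yuan's formulation. A base point of a map from a Berkovich space is *smooth* if, over a neighborhood of it, the map is isomorphic to the tropicalization map of a torus over an open set. Over its smooth points the map is called an *affinoid torus fibration* [KS1].

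**Conjecture 1.1** ([Y2]). A Calabi–Yau manifold $X$ has a graded Lagrangian fibration $\pi:X\to B$ for which there is a Berkovich space with a tropically continuous fibration $f$ onto $B$ satisfying three conditions. The maps $\pi$ and $f$ have the same singular locus. They induce the same integral affine structure on its complement $B_0$. Over $B_0$, the map $f$ is the family Floer dual of $\pi$.

Let $C$ be a compact Riemann surface of genus $g\ge2$. Let $n\geq 2$ with $(g,n)\ne(2,2)$, and let $d$ be prime to $n$. Take $G=GL_n$ or $SL_n$.

On the A-side, $X$ is the moduli space of stable Higgs bundles of rank $n$ and degree $d$, with fixed determinant and zero trace if $G=SL_n$. Its symplectic form is the real part $\omega$ of the holomorphic symplectic form. The Hitchin map $\pi:X\to B$ is a special Lagrangian fibration. We write $\Delta$ for its discriminant and $B_0=B\setminus\Delta$.

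On the B-side, we take
$$Y=\operatorname{Hom}(\pi_1C,GL_n)/\!/GL_n$$
if $G=GL_n$. If $G=SL_n$, we take the quotient of this variety by $\operatorname{Hom}(\pi_1C,\mathbb G_m)$, which is the identity component of the $PGL_n$ character variety.

**Theorem 1.2.** *There is a continuous proper surjection $f:Y_\Lambda^{\rm an}\to B$ such that:*

1. *the singular locus of $f$ is $\Delta$;*
2. *$f$ and $\pi$ induce the same integral affine structure on $B_0$;*
3. *$f^{-1}(B_0)\to B_0$ is isomorphic to the family Floer dual fibration $X_0^\vee\to B_0$ of $(X,\pi)$.*

In particular, the family Floer mirror is an open subspace of an affine algebraic variety and is independent of $d$.

The theorem gives Conjecture 1.1 for $X$ with one qualification: over $\Delta$ we prove that $f$ is continuous, and we do not claim tropical continuity there. The Floer-theoretic foundations are those of [Y1]. Section 3.2 lists exactly what we use.

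*Proof of Theorem 1.2 in a nutshell.* A point of $Y^{\rm an}$ is a local system over a non-archimedean field. It carries a harmonic family of norms, whose slopes trace out a spectral curve. This defines $f$ (§5). By gluing local models of such norms, we construct torus charts of $f$ over $B_0$ (§6).

Both $f$ and the family Floer mirror are then glued by power series of the same kind. Near a nodal spectral curve, both agree with Yuan's focus-focus model below some fixed energy (§3, §6.5).

Rotating the Higgs field gives a canonical comparison of the two gluings at generic base points. Let $m(b)$ be the lowest energy at which this comparison jumps along the circle orbit of $b$. We show that $-\log m$ is plurisubharmonic, and that the agreement near nodal curves makes it extend over all of $B$. Since $m$ is homogeneous of degree one, this forces $m=\infty$ (§4). ∎

### 1.2 Relation to earlier work

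Kontsevich–Soibelman [KS2] introduced the idea that wall-crossing on the base of a complex integrable system is determined by initial data on the discriminant. Their factorization by phases, an analogue of the Stokes factorization, underlies §4.1. Lu [Lu] compared rank two Hitchin systems with the Gross–Siebert algorithm. The phase constraint (2.2) on disks is used by Lin [Li] and Solomon–Verbitsky [SV].

The passage from harmonic maps into buildings to spectral covers goes back to Gromov–Schoen and Katzarkov. Its relation to WKB asymptotics is studied in [KNPS]. Our charts are a form of the non-abelianization of Gaiotto–Moore–Neitzke [GMN]. Kuwagaki [Ku] constructed non-abelianization over the Novikov field, and Nho [Nh] related it to Floer theory in $T^*C$. We use a cell decomposition in place of a spectral network. The dimension counts in Lemmas 5.3 and 6.2 are modeled on microlocal Morse theory, and the change of chart in §6.5 is the Fock–Goncharov flip [FG].

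Homological mirror symmetry for certain character varieties is studied in [BHOS, HS]. For a closed-string approach to singular SYZ fibers, see [Gr].

## 2. Hitchin fibration and its integral affine structure

Until §7.2 we take $G=GL_n$.

### 2.1 Lagrangian fibration

The facts in this subsection are standard [Hi, BNR, DM, HT].

The base $B=\bigoplus_{i=1}^nH^0(C,K_C^i)$ has complex dimension $N=n^2(g-1)+1$. A point $b$ is a monic polynomial $P_b(\lambda)$ in the tautological form $\lambda$ on $T^*C$. It defines the spectral curve $p:\Sigma_b\to C$, and $B_0$ is the locus where $\Sigma_b$ is smooth. For $b\in B_0$, the curve is connected of genus $N$, and $L_b=\pi^{-1}(b)$ is a torsor under its Jacobian. Put
$$\Gamma_b=H_1(\Sigma_b;\mathbb Z)=H_1(L_b;\mathbb Z),\qquad Z_\gamma(b)=\int_\gamma\lambda .$$
Scaling $\lambda$ gives a $\mathbb C^*$-action on $B$ with positive weights, and
$$Z_\gamma(t\cdot b)=tZ_\gamma(b).\tag{2.1}$$

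We normalize the holomorphic symplectic form as $\Omega=d\theta$ with $\int_\gamma\theta=Z_\gamma$. The functions $\operatorname{Re}Z_\gamma$ are then action coordinates for $\omega=\operatorname{Re}\Omega$. Thus $\operatorname{Re}Z$ and $\operatorname{Im}Z$ are local diffeomorphisms from $B_0$ to $\operatorname{Hom}(\Gamma,\mathbb R)$.

The hyperkähler metric provides a complex structure $J$ for which $\omega$ is Kähler with an exhausting potential. So $X$ is exact and convex at infinity. The fibers $L_b$ are special Lagrangian, and $\operatorname{Im}\Omega$ vanishes on $J$-complex lines. Hence a disk $u$ with boundary on $L_b$ satisfies
$$\int u^*\omega=\operatorname{Re}Z_{\partial u}(b),\qquad\text{and}\quad \operatorname{Im}Z_{\partial u}(b)=0\ \text{ if $u$ is $J$-holomorphic}.\tag{2.2}$$

### 2.2 Nodal spectral curves

**Lemma 2.1.** *The set $\Delta$ is an irreducible hypersurface. On a dense Zariski open $\mathbb C^*$-invariant subset $\Delta^{\rm nod}$, the spectral curve is irreducible, its only singularity is one node, and both branches at the node are unramified over $C$.*

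*Proof.* Since $(g,n)\neq(2,2)$, the bundle $K_C^n$ is very ample. Also $K_C^{n-1}$ is base point free. So the linear system of spectral curves embeds $T^*C$ in a projective space, and the $1$-jet of $P_b$ at a given point can be prescribed. The variety of pairs consisting of $b$ and a singular point of $\Sigma_b$ is therefore irreducible, and $\Delta$ is an affine part of the dual variety.

By biduality [GKZ, Ch. 1], a general tangent hyperplane is tangent along a linear space. If that space is a point, the tangency is a node. A spectral curve contains no line, since all its components cover $C$. So the general singular member has exactly one node. It is irreducible because two components would meet in at least $2g-2$ points.

The branches are unramified when $\partial_\lambda^2P_b\ne0$ at the node. This is an open condition on the variety of pairs, and it holds at a general point of $\lambda=0$ for $P=\lambda^2P'$ with $P'$ general. ∎

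Let $c\in\Delta^{\rm nod}$. For $b$ near $c$, the two sheets near the node have the form
$$\lambda=\lambda_0\pm\sqrt{x^2-a(b)}\,dx,\tag{2.3}$$
where $\lambda_0$ is holomorphic and the coordinate $x$ depends holomorphically on $b$ [HM]. The function $a$ is a reduced equation of $\Delta$. The period $Z_\delta$ of the vanishing cycle $\delta$ is a nonzero constant times $a$. The cycle $\delta$ is nonseparating, and the monodromy of $\Gamma$ is the Picard–Lefschetz transformation.

The fiber $\pi^{-1}(c)$ is a compactified Jacobian. Its singular locus $O$ is a torsor under the Jacobian of the normalization of $\Sigma_c$. Near a point of $O$, the map $\pi$ has the form $(uv,t_2,\dots,t_N)$ [CKV]. So, for the real integrable system, $O$ is a compact nondegenerate orbit with a single focus-focus component.

## 3. Quantum correction and T-duality construction

### 3.1 The sheaf of gluing maps

Exactness lets us work over $\mathbb C$ with the trivial absolute value, and extend scalars to $\Lambda$ at the end.

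Let $\mathcal T\to B_0$ be the uncorrected dual fibration. Its fiber over $b$ is the set of points $z\in\operatorname{Hom}(\Gamma_b,\mathbb G_m)^{\rm an}$ with $|z^\gamma|=e^{-\operatorname{Re}Z_\gamma(b)}$ for all $\gamma$. Write $\mathcal T(U)$ for its part over $U$. Let $\mathcal A$ be the sheaf on $B_0$ of automorphisms $h$ of $\mathcal T$ such that $|h^*z^\gamma/z^\gamma-1|<1$ for all $\gamma$.

Fix a norm on $\Gamma_b\otimes\mathbb R$. For $\rho>0$, consider the convex cone
$$Q_b(\rho)=\{\mu:\operatorname{Re}Z_\mu(b)\ge\rho\|\mu\|\}.$$
For such a cone $Q$, let $\mathcal G(Q)$ be the pro-unipotent group of elements
$$\exp\Big(\sum_{0\ne\mu\in Q\cap\Gamma}z^\mu\partial_{v_\mu}\Big),\qquad v_\mu\in\operatorname{Hom}(\Gamma,\mathbb C),\quad \partial_vz^\gamma=v(\gamma)z^\gamma .$$
We call $v_\mu$ the *coefficient* of $\mu$. If $v_\mu\neq0$, we call $\mu$ a *charge* of the element. The *energy* of $\mu$ is $\operatorname{Re}Z_\mu$.

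A Laurent series over $\mathbb C$ converges with norm $<1$ near the fiber over $b$ exactly when it is supported in some $Q_b(\rho)\setminus\{0\}$. Hence
$$\mathcal A_b=\bigcup_{\rho>0}\mathcal G(Q_b(\rho)).$$
For $\epsilon>0$, let $\mathcal A^\epsilon\subset\mathcal A$ be the normal subsheaf of elements whose charges all have energy $>\epsilon$.

Twisting $\mathcal T$ by an $\mathcal A$-torsor gives an affinoid torus fibration over $B_0$, with the integral affine structure of $\pi$. Isomorphic torsors give isomorphic fibrations.

There is a distinguished torsor near $\Delta^{\rm nod}$. Let $W$ be a small neighborhood of a nodal point, and cover $W\setminus\Delta$ by the two slit domains
$$W^\pm=W\setminus\{Z_\delta\in\mp i\mathbb R_{\ge0}\}.$$
Transport $\gamma$ from the half $\operatorname{Re}Z_\delta>0$ to the half $\operatorname{Re}Z_\delta<0$. Define $k(\gamma)\in\mathbb Z$ by requiring that transport through $W^-$ equal transport through $W^+$ plus $k(\gamma)\delta$. Up to an overall sign, $k(\gamma)$ is the intersection number of $\gamma$ with $\delta$.

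The *standard torsor* $\mathcal P_{\rm std}$ is trivial on $W^\pm$. Its transition from the $+$ chart to the $-$ chart is
$$z^\gamma\mapsto z^\gamma(1+z^{\delta})^{k(\gamma)}\quad(\operatorname{Re}Z_\delta>0),\qquad z^\gamma\mapsto z^\gamma(1+z^{-\delta})^{k(\gamma)}\quad(\operatorname{Re}Z_\delta<0).\tag{3.1}$$
By the definition of $k$, the two formulas are restrictions of one birational map. The torsor does not depend on the sign of $\delta$. It is the gluing found in [Y2, §3.3] at a single focus-focus point.

**Definition 3.1.** An $\mathcal A$-torsor $\mathcal P$ is *standard along $\Delta$* if each $S^1$-orbit in $\Delta^{\rm nod}$ has a neighborhood $W$ such that, for some $\epsilon>0$,
$$\mathcal P/\mathcal A^\epsilon\cong\mathcal P_{\rm std}/\mathcal A^\epsilon\quad\text{over }W\setminus\Delta .$$

### 3.2 Family Floer construction: review

The main theorem of [Y1] applies to a smooth fibration by graded Lagrangian tori in a symplectic manifold that is convex at infinity, provided the obstruction ideals of the fibers vanish. We give the fibers their translation-invariant spin structures. We use three features of the construction.

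**(F1)** A fiber, with a tame almost complex structure and auxiliary choices, gives a torus chart over a small neighborhood of its base point. A short path $(L_t,J_t)$ gives a gluing map
$$\mathbf y^\gamma\mapsto\mathbf y^\gamma\exp\Big\langle\gamma,\sum_{\beta\neq 0}T^{\omega(\beta)}\mathbf y^{\partial\beta}\,\mathfrak f_\beta\Big\rangle,\qquad \mathfrak f_\beta\in H^1(L;\mathbb R).$$
Here $\mathfrak f_\beta=0$ unless $\beta$ is a sum of classes of stable holomorphic disks occurring along the path. By the reverse isoperimetric inequality, the energies of these classes vary by a factor of at most $2$ over a sufficiently small chart.

**(F2)** The gluing maps are independent of the choices made along the path, and they satisfy the cocycle condition. A path of almost complex structures gives an isomorphism of mirrors by maps of the same form.

**(F3)** The terms of energy at most $E$ are constructed from the moduli spaces of disks of energy at most $E$, with their orientations and boundary evaluation maps.

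We also use that, in a connected family of graded Lagrangians, the obstruction ideal vanishes for all members if it vanishes for one [Y4].

### 3.3 Small disks near a nodal fiber

**Proposition 3.2.** *The family Floer mirror of $(X,\pi)$ exists. It is the base change to $\Lambda$ of the twist of $\mathcal T$ by an $\mathcal A$-torsor $\mathcal P_A$, and $\mathcal P_A$ is standard along $\Delta$.*

*Proof.* For almost every $b$, no period $Z_\mu(b)$ with $\mu\ne0$ is real. By (2.2), such a fiber bounds no nonconstant $J$-holomorphic disk. Hence all obstruction ideals vanish.

Put $z^\gamma=T^{\operatorname{Re}Z_\gamma}\mathbf y^\gamma$. Then (2.2) gives $T^{\omega(\beta)}\mathbf y^{\partial\beta}=z^{\partial\beta}$. So the gluing maps of (F1) are sections of $\mathcal A$, and they define $\mathcal P_A$. Now fix $c\in\Delta^{\rm nod}$.

*Step 1: a local model.* By [MZ], a neighborhood $\mathcal N$ of the singular orbit $O$ is isomorphic, as a Lagrangian fibration, to the product of a linear focus-focus ball with $T^{2N-2}\times D^{2N-2}$.

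The theorem of [MZ] allows a quotient by a finite group, which acts by translations on the torus and by rotations on the ball. This twist can be removed. Extend the rotation character of the finite group to a character of the torus, and use it to shear the action-angle coordinates.

The same normal form applies to the model
$$X_{\rm mod}=\{uv=\zeta-1,\ \zeta\ne0\}\times(\mathbb C^*)^{2N-2}.$$
Its first factor is fibered by $(\tfrac12(|u|^2-|v|^2),|\zeta|)$, as in [Y2]. So we may regard $\mathcal N$ as an open subset of $X_{\rm mod}$. Choose a path of tame structures $J_s$ from $J$ to a structure $J_1$ that equals the model structure near $O$. Take the path constant outside $\mathcal N$, and then shrink $\mathcal N$ so that $J_1$ is the model structure on it.

*Step 2: small disks stay in $\mathcal N$.* Outside a smaller neighborhood of $O$, the fibers over points near $c$ have uniformly bounded geometry. The monotonicity lemma gives $\epsilon>0$ and a neighborhood $W$ of $c$ with the following property. For $b\in W\setminus\Delta$, every nonconstant $J_s$-disk on $L_b$ of energy at most $2\epsilon$ lies in $\mathcal N$. The same holds in the model.

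The boundary class of such a disk lies in
$$\ker\big(H_1(L_b\cap\mathcal N)\to H_1(\mathcal N)\big)=\mathbb Z\delta .$$
So, modulo $\mathcal A^\epsilon$, the gluing maps for $J$ have charges in $\mathbb Z\delta$. By (F2), they are equivalent to those for $J_1$ through maps with charges in $\mathbb Z\delta$.

*Step 3: the gluing for $J_1$.* In the model, disks are constant in the second factor. They occur only over two walls, one in each half $\pm\operatorname{Re}Z_\delta>0$.

The gluing across these walls is (3.1), by the argument of [Y2, §3.3]. The circle symmetry preserves $z^\delta$. Matching the superpotentials obtained by adding $\{\zeta=0\}$ gives the factor $1+z^{\pm\delta}$. Each remaining coordinate is preserved, since it is the superpotential obtained by completing the corresponding $\mathbb C^*$ to $\mathbb C$.

In both $X$ and $X_{\rm mod}$, action-angle coordinates identify the pair $(L_b,L_b\cap\mathcal N)$ with $T^{2N-1}\times(S^1,\text{an interval})$. The identification over $\mathcal N$ therefore extends to the tori along a short path, and it respects the spin structures. By Step 2, it identifies the moduli spaces of small disks.

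By (F1)–(F3), the $J_1$-gluing modulo $\mathcal A^\epsilon$ is thus trivial within each of the two chambers and equals (3.1) across the walls. Using (3.1), the two chamber trivializations extend to $W^\pm$. We obtain an isomorphism $\mathcal P_A/\mathcal A^\epsilon\cong\mathcal P_{\rm std}/\mathcal A^\epsilon$ over $W\setminus\Delta$, given by maps with charges in $\mathbb Z\delta$.

*Step 4: patching along the orbit.* Cover $S^1\cdot c$ by finitely many such neighborhoods, each a product of an open subset of $\Delta$ with a $Z_\delta$-disk. Use the smallest of their $\epsilon$'s. On an overlap, two of our isomorphisms differ by an automorphism with charges in $\mathbb Z\delta$.

On either slit domain, its coefficient of $j\delta$ is well defined and locally constant on $\{j\operatorname{Re}Z_\delta\le\epsilon\}$. It vanishes where $j\operatorname{Re}Z_\delta\le0$. Every point of the first set is joined within it to the second, by shrinking $Z_\delta$ and then rotating it. So the automorphism is trivial modulo $\mathcal A^\epsilon$, and the local isomorphisms patch. ∎

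## 4. Rigidity of quantum correction

**Theorem 4.1.** *Any two $\mathcal A$-torsors on $B_0$ that are standard along $\Delta$ are isomorphic.*

The proof uses only (2.1), the fact that $\operatorname{Im}Z$ is a local diffeomorphism, and the fact that $\Delta\setminus\Delta^{\rm nod}$ has codimension at least two in the vector space $B$.

### 4.1 Canonical sections along half-circles

An *order at $b$* is a translation-invariant total order $\succ$ on $\Gamma_b$ such that $\operatorname{Im}Z_\mu(b)>0$ implies $\mu\succ0$. We call $b$ *generic* if $\operatorname{Im}Z_\mu(b)\neq0$ for all $\mu\ne0$. A generic point has a unique order.

Let $I_b$ be the open arc $\vartheta\mapsto e^{i\vartheta}\cdot b$, $|\vartheta|<\pi/2$. Along it, the energy of $\mu$ is
$$\cos\vartheta\,\big(\operatorname{Re}Z_\mu(b)-\tan\vartheta\,\operatorname{Im}Z_\mu(b)\big).\tag{4.1}$$

**Lemma 4.2.** *Let $\mathcal P$ be an $\mathcal A$-torsor, and let $q$ be a section near $b_0\in B_0$. There are a neighborhood $U$ of $b_0$ and a cone $Q=Q_{b_0}(\rho)$ with the following properties.*

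1. *To each $b\in U$ and each order at $b$, one can assign a section of $\mathcal P$ along $I_b$ whose germ at $b$ is $q\sigma$ with $\sigma\in\mathcal G(Q)$.*
2. *Each coefficient of $\sigma$ depends on $(b,\succ)$ only through the signs of finitely many elements of $\Gamma$.*
3. *Any two sections along $I_b$ differ by an element whose charges satisfy $Z_\mu(b)\in\mathbb R_{>0}$. In particular, the section is unique when $b$ is generic.*

*Proof.* Divide the closed half-circle of $b_0$ at points $-\pi/2<\vartheta_1<\dots<\vartheta_r<\pi/2$, one of which is $0$. Choose the division so that $\mathcal P$ has sections $q_0,\dots,q_r$ near the successive closed subarcs. These sections also cover the half-circles of all nearby $b$.

An order splits the Lie algebra of each $\mathcal G(Q')$ into two subalgebras, with charges $\prec0$ and $\succ0$. So every element factors uniquely as $h=h^-h^+$, with $h^-$ having charges $\prec0$ and $h^+$ having charges $\succ0$. Suppose $h$ is a germ at $e^{i\vartheta_j}\cdot b$. By (4.1), the factor $h^+$ extends along $(-\pi/2,\vartheta_j]$, and $h^-$ extends along $[\vartheta_j,\pi/2)$.

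Start with $s=q_0$. Given $s$ on $(-\pi/2,\vartheta_j]$, write $s=q_jh^-h^+$ at $\vartheta_j$. Replace $s$ by $s(h^+)^{-1}$, and continue it by $q_jh^-$ on the next subarc. After $r$ steps we have a section along $I_b$.

The cones in this procedure can be chosen uniformly. Suppose a charge $\mu$ of $h^\pm$ has energy at least $\rho'\|\mu\|$ at $\vartheta_j$. By (4.1), its energy is at least $\rho'\|\mu\|\cos\vartheta_i/\cos\vartheta_j$ at each $\vartheta_i$ to which $h^\pm$ is extended. Replacing $b$ by $b_0$ changes energies by an arbitrarily small multiple of $\|\mu\|$. There are finitely many steps, so (1) follows.

Each coefficient of a product or a factorization involves finitely many charges. This gives (2).

For (3), a charge of a section of $\mathcal A$ along $I_b$ has positive energy for all $|\vartheta|<\pi/2$. By (4.1), its period at $b$ is real and positive. ∎

### 4.2 The first discrepancy

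Let $\mathcal P,\mathcal P'$ be two torsors. At a generic $b$, let $\iota_b:\mathcal P_b\to\mathcal P'_b$ be the isomorphism of stalks that matches the unique sections along $I_b$.

Choose sections $q,q'$ near $b_0$, and write $\iota_b(q)=q'\kappa(b)$. In the notation of Lemma 4.2,
$$\kappa=\sigma'\sigma^{-1}\in\mathcal G(Q).$$
Let $F^E$ and $F^{>E}$ be the normal subgroups of $\mathcal G(Q)$ whose charges have energy $\ge E$, respectively $>E$, at $b_0$. Define
$$e(b_0)=\sup\{E:\ \kappa\bmod F^E\text{ is constant on the generic points near }b_0\}\in(0,\infty].$$
This number does not depend on $q$, $q'$ or $Q$.

The function $e$ is lower semicontinuous, because energies on $Q$ change by a factor close to $1$ when $b_0$ moves slightly. Sections of $\mathcal A$, and of its torsors, extend uniquely along $\mathbb R_{>0}$-orbits. Hence $e(t\cdot b)=t\,e(b)$ for $t>0$.

**Lemma 4.3.** *Suppose $E=e(b_0)<\infty$. Then there is $\mu\in\Gamma$ with $Z_\mu(b_0)=E$ such that $e(b)\le Z_\mu(b)$ at every $b$ near $b_0$ where $Z_\mu(b)$ is real.*

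*Proof.* Only finitely many elements of $Q\cap\Gamma$ have energy at most $E$. After changing $q'$, we may therefore assume $\kappa(b)\in F^E$ for all generic $b$ near $b_0$. Let $v_\mu(b)$ be the coefficients of $\kappa(b)$ with $\operatorname{Re}Z_\mu(b_0)=E$. At least one of them is nonconstant on every neighborhood of $b_0$.

By Lemma 4.2(2), these coefficients are constant on the chambers of a finite arrangement of hyperplanes $\{\operatorname{Im}Z_\nu=0\}$. Take a neighborhood that is convex in the coordinates $\operatorname{Im}Z$ and meets only those hyperplanes of the arrangement that contain $b_0$.

Cross such a hyperplane at a point $b_1$ where only rational multiples of $\nu$ have real period. There are two orders at $b_1$. On any finite subset of $\Gamma$, they agree with the orders at nearby generic points on the two sides. Lemma 4.2(3) gives $\sigma_+=\sigma_-h$ and $\sigma'_+=\sigma'_-h'$, where $h,h'$ have charges in $\mathbb Q\nu$. Therefore
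$$\kappa_-^{-1}\kappa_+=\sigma_-(h'h^{-1})\sigma_-^{-1}.$$
The left side lies in $F^E$, and conjugation acts trivially on $F^E/F^{>E}$. So $v_\mu$ can jump here only if $\mu\in\mathbb Q\nu$.

Thus each $v_\mu$ depends only on the sign of $\operatorname{Im}Z_\mu$. Take $\mu$ for which $v_\mu$ is nonconstant. Its hyperplane passes through $b_0$, and $v_\mu$ jumps at every nearby point $b$ of that hyperplane. This gives $e(b)\le Z_\mu(b)$. ∎

### 4.3 Proof of Theorem 4.1

Put
$$m(b)=\min_{\vartheta\in\mathbb R}e(e^{i\vartheta}\cdot b),\qquad u=-\log m:B_0\to[-\infty,\infty).$$
The function $u$ is upper semicontinuous and $S^1$-invariant, and $u(t\cdot b)=u(b)-\log t$ for $t>0$.

*The function $u$ is plurisubharmonic or identically $-\infty$.* Suppose $m(b_0)<\infty$. After a rotation, $m(b_0)=e(b_0)$. Take $\mu$ from Lemma 4.3. Any $b$ near $b_0$ can be rotated slightly so that $Z_\mu$ becomes real. Hence
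$$u(b)\ge-\log|Z_\mu(b)|,$$
with equality at $b_0$. The right side is pluriharmonic, so $u$ satisfies the sub-mean inequality on all small complex disks centered at $b_0$.

*The function $u$ is bounded above near $\Delta^{\rm nod}$.* Both torsors are standard along $\Delta$. So there is an isomorphism $j:\mathcal P/\mathcal A^\epsilon\to\mathcal P'/\mathcal A^\epsilon$ over $W\setminus\Delta$, where $W$ is an invariant neighborhood of a given orbit.

Let $b\in W\setminus\Delta$ be generic, with canonical sections $s,s'$. Then $j(s)$ and $s'$ differ by a section of $\mathcal A/\mathcal A^\epsilon$ along $I_b$. Its coefficient of $\mu$ is locally constant on the part of $I_b$ where the energy of $\mu$ is at most $\epsilon$.

Suppose $0<\operatorname{Re}Z_\mu(b)\le\epsilon$. Since $Z_\mu(b)$ is not real, this energy decreases to zero in one direction within $I_b$. So the coefficient vanishes. Thus $\iota_b\equiv j$ modulo $\mathcal A^\epsilon$ for all generic $b$. It follows that $e\ge\epsilon$ on $W\setminus\Delta$, and $u\le-\log\epsilon$ there.

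*Conclusion.* A plurisubharmonic function extends across a hypersurface near which it is bounded above. It also extends across any analytic set of codimension at least two. Hence $u$ is bounded above near $0\in B$. Letting $t\to0$ in $u(t\cdot b)=u(b)-\log t$ gives $u\equiv-\infty$.

So $e\equiv\infty$. Every coefficient of $\kappa$ is then constant on the generic points of each small connected neighborhood. The germs $\iota_b$ are therefore the germs of one isomorphism $\mathcal P\to\mathcal P'$. ∎

## 5. The mirror dual fibration

### 5.1 Harmonic norms

From now on, $\mathbb K$ denotes an algebraically closed, spherically complete valued extension of the trivially valued field $\mathbb C$, with $|\mathbb K^\times|=\mathbb R_{>0}$. We write $\mathfrak m$ for the maximal ideal of its valuation ring. Every Berkovich point is represented over such a field, and any two representatives can be compared over a larger one.

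Every ultrametric norm on $\mathbb K^r$ has an orthonormal basis. So its *reduction* $\{\|v\|\le1\}/\{\|v\|<1\}$ has dimension $r$ over the residue field.

A subset of $C$ is *negligible* if it is closed and has zero length. Such a set does not locally disconnect $C$. It is removable for bounded holomorphic functions and for Lipschitz subharmonic functions.

Let $V$ be a $\mathbb K$-local system on an open subset of $C$. Consider a family of ultrametric norms $\|\cdot\|_x$ such that the functions $\log\|v\|_x$ are locally Lipschitz, uniformly in the nonzero flat section $v$. A *splitting frame* is a local flat basis $e_i$ that is orthogonal at every point and for which each $\varphi_i=\log\|e_i\|$ is harmonic. Its *slopes* are the holomorphic forms $\lambda_i$ with $d\varphi_i=\operatorname{Re}\lambda_i$.

We call the family a *harmonic norm* if splitting frames exist near every point outside a negligible set. Duals, tensor products and exterior powers inherit harmonic norms. In splitting frames, an entry $a_{ij}$ of a flat map $a:V\to V'$ has norm $|a_{ij}|e^{\varphi'_i-\varphi_j}$, and $\|a\|$ is the maximum of these.

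**Lemma 5.1.** *For a nonzero flat map $a$ between harmonic norms, $\log\|a\|$ is subharmonic. If $\|a\|\le1$ near a point where both norms split, every entry joining frame vectors of different slopes has norm $<1$ at that point.*

*Proof.* Off a negligible set, $\log\|a\|$ is locally a maximum of harmonic functions. The second claim holds because a nonconstant harmonic function has no local maximum. ∎

We need one more local observation.

> $(*)$ If $a$ is a flat isomorphism and all $\|\wedge^k a\|$ are constant, then $V$ and $V'$ have the same slopes, with multiplicities.

To see this, take an entry of maximal norm at a point. By the maximum principle, its norm is constant. It therefore joins frame vectors of equal slope. Row and column operations with this entry as pivot are isometric changes of frame. They reduce $a$ to $a_{11}\oplus a'$, and $\|\wedge^{k+1}a\|=\|a\|\,\|\wedge^ka'\|$. Induction on the rank proves $(*)$.

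Applied to the identity, $(*)$ shows that $\prod_i(\lambda-\lambda_i)$ does not depend on the frame. Its coefficients are bounded, so they extend holomorphically. For a rank $n$ harmonic norm on all of $C$, this polynomial is $P_b$ for some $b\in B$. We call $b$ the *type* of the norm. The Lipschitz constant of the norm is bounded by the size of the roots of $P_b$.

**Lemma 5.2.** *Let $V$ have a harmonic norm of type $b$ on $C$. Then $b$ depends only on the semisimplification of $V$. If $b\in B_0$, then $V$ is irreducible.*

*Proof.* For two harmonic norms on the same $V$, Lemma 5.1 shows that all $\|\wedge^k\mathrm{id}\|$ are constant. By $(*)$, their types agree.

Let $V_1\subset V$ be a local subsystem of rank $k$, and let $w$ be a local flat generator of $\wedge^kV_1$. The function $\log\|w\|$ is subharmonic and defined up to additive constants. Its Laplacian is a positive exact current on $C$, so it vanishes.

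In a splitting frame, one Plücker coordinate $w_I$ therefore has maximal norm throughout a connected neighborhood. So $V_1$ has a basis $e_i+\sum_{j\notin I}c_{ji}e_j$, $i\in I$, with $\|c_{ji}e_j\|\le\|e_i\|$. Together with the $e_j$ for $j\notin I$, this is again a splitting frame.

Hence the subspace norm on $V_1$ and the quotient norm on $V/V_1$ are harmonic, and their polynomials multiply to $P_b$. Both claims follow. ∎

### 5.2 Limits of harmonic norms

Suppose $V_j$ are harmonic norms over fields $\mathbb K_j$, whose types converge to $b$ along an ultrafilter. Bounded families modulo families tending to zero form a valued field and a local system $V_\infty$ over it. The common Lipschitz bound gives a Lipschitz family of norms on $V_\infty$. Orthonormal bases pass to the limit, so $V_\infty$ has rank $n$. We extend scalars to a field as in §5.1.

**Lemma 5.3.** *The norm on $V_\infty$ is harmonic of type $b$.*

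*Proof.* Near all but finitely many points $x_0$, the distinct roots of $P_b$ are holomorphic forms $\mu_\alpha$ that are pairwise different at $x_0$. Let $n_\alpha$ be their multiplicities, and put $\psi_\alpha=\operatorname{Re}\int\mu_\alpha$.

Choose a small square $S$ about $x_0$ such that no $d(\psi_\alpha-\psi_\beta)$, $\alpha\neq\beta$, annihilates the direction of a side anywhere on $S$. For each $j$, translate $S$ slightly so that $V_j$ splits along $\partial S$. Let $\ell$ be an affine function whose maximum on $S$ is $0$, attained only at a corner $o$.

Fix $\alpha$ and a small $\eta>0$. On the space of flat sections of $V_j$ over $S$, define
$$\|v\|_S=\sup_{x\in S}\|v\|_x\,e^{-\psi_\alpha+\eta\ell}.$$
For almost all $j$, the slopes of $V_j$ form groups of sizes $n_\beta$ very close to the $\mu_\beta$. The gradient of $\varphi_i-\psi_\alpha+\eta\ell$ then lies in an open quadrant depending only on the group of $i$. So this function can have a local maximum on $S$ only at the corresponding corner. For the group $\alpha$, that corner is $o$.

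If $\|v\|_S=1$, Lemma 5.1 shows that some component of $v$ attains this value on $\partial S$. It can do so only at its own corner. Recording each group of components at its corner thus gives an injection from the reduction of $\|\cdot\|_S$ to a space of dimension $n$. This injection is a bijection.

Consequently, there are $n_\alpha$ sections with $\|v\|_S\le1$ that agree at $o$, up to smaller terms, with the normalized frame vectors of the group $\alpha$. Apply the same argument to $V_j^*$ with the weight $e^{\psi_\alpha+\eta\ell}$. It gives $n_\alpha$ covectors whose pairing matrix with these sections is the identity modulo $\mathfrak m$.

Let $\eta$ tend to zero slowly along the ultrafilter, enlarging the index set if necessary. Give $M_\alpha=\mathbb K^{n_\alpha}$ the standard norm times $e^{\psi_\alpha}$. In the limit we get flat maps $M_\alpha\to V_\infty\to M_\alpha$ of norm at most $1$ near $x_0$, whose composite is an isometry.

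For $\beta\ne\alpha$, the composite $M_\alpha\to V_\infty\to M_\beta$ has norm $<1$ by Lemma 5.1. Hence $\bigoplus M_\alpha\to V_\infty$ is an isometric isomorphism near $x_0$. ∎

### 5.3 Construction of the fibration

**Proposition 5.4.** *Taking the type of a harmonic norm defines a continuous proper map $f:Y^{\rm an}\to B$.*

*Proof.* Norms on $\mathbb K^r$ modulo scaling form a complete Euclidean building. Its apartments correspond to orthogonal bases, and its points at infinity correspond to weighted flags [Pa].

An irreducible representation fixes no point at infinity, so it admits an equivariant, locally Lipschitz harmonic map to this building [KoS; BDM, Theorem 1.3]. Outside a closed set of Hausdorff dimension zero, that map locally takes values in one apartment [BDM, Theorem 1.1]. Fix the scale by a norm on the determinant with harmonic logarithm, which exists by Hodge theory. This gives a harmonic norm. Direct sums handle semisimple representations, and Lemma 5.2 shows that $f$ is well defined.

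The coordinate ring of $Y$ is generated by traces. So Lemma 5.3 implies the following: if $f(y_j)\to b$ along an ultrafilter, then $y_j$ converges to a point $y$ with $f(y)=b$. Thus preimages of compact sets are compact. For continuity, it remains to exclude $y_j\to y$ with $f(y_j)\to\infty$.

For $t>0$, let $y^t$ be the point obtained by raising the seminorm to the power $t$. Then $f(y^t)=t\cdot f(y)$. Choose $t_j\to0$ such that $f(y_j^{t_j})\to b\ne0$. The limit $y_\infty$ of $y_j^{t_j}$ has type $b$, and all traces have absolute value at most $1$ at $y_\infty$.

A semisimple representation with bounded traces is bounded, since the trace form on its image algebra is nondegenerate. It therefore preserves a norm, which is harmonic of type $0$. This contradicts $b\neq0$. ∎

## 6. The mirror analytic structure

### 6.1 Local models at branch points

A *cluster* is a connected component of the preimage, in a spectral curve, of a small disk in $C$.

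**Lemma 6.1.** *Consider a smooth point of $\Sigma_c$ over $x_0$ with ramification index $k$. There is a $k$-dimensional complex vector space $M$ with the following property. For $b$ near $c$, the space $M\otimes\mathbb K$ has a harmonic norm near $x_0$ whose slopes are the sheets of this cluster of $\Sigma_b$. Near each $x\ne x_0$, one basis of $M$ is a splitting frame for all $b$ near $c$, and its norms are continuous in $b$.*

*Proof.* The case $k=1$ is clear. Otherwise put $x_0=0$ and $\lambda=y\,dx$. The cluster is a graph $x=S_b'(y)$ near a point $y_0$. On a small closed disk about $y_0$, consider
$$F_{x,b}(y)=\operatorname{Re}\big(xy-S_b(y)\big).$$
At $(x,b)=(0,c)$, this function has one critical point, with value $0$ after normalization, and $k+1$ valleys. Pick a point in each valley, and let $M$ be the reduced $H_0$ of these points with complex coefficients.

Fix a small $t_0>0$, and take $(x,b)$ close to $(0,c)$. Then $\{F\le-t_0\}$ has $k+1$ contractible components, and $\{F\le t_0\}$ is contractible. In between, the topology changes only at the critical points $y_i$, which are the sheets of the cluster over $x$. Put
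$$M_t=\ker\big(M\to H_0(\{F\le t\})\big),\qquad\log\|v\|_x=\min\{t\geq -t_0:v\in M_t\}\quad(v\ne0),$$
and extend this norm to $M\otimes\mathbb K$. It is Lipschitz in $x$ because $F$ is.

Off the branch points, the $y_i$ are $k$ nondegenerate saddles, and each joins two components. Let $e_i$ be the difference of the two ends of a descending path through $y_i$. The $e_i$ form a basis adapted to the filtration. Moreover $\log\|e_i\|=F(y_i)$, whose differential is $\operatorname{Re}(y_i\,dx)$. The paths persist under small changes of $(x,b)$, so the same basis works nearby. ∎

### 6.2 Abelianization

Let $V$ have type $b\in B_0$. By Lemma 5.1, two splitting frames differ by an isometric matrix whose off-diagonal entries have norm $<1$. The diagonal entries therefore form a cocycle modulo $1+\mathfrak m$. They define a flat $\mathbb K^\times/(1+\mathfrak m)$-torsor $\operatorname{gr}V$, with a norm, on $\Sigma_b$ minus a negligible set.

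**Lemma 6.2.** *Every $x_0\in C$ is the center of a disk $D$, depending only on $b$, with the following property. Let $V,V'$ be harmonic norms of type $b$ on $D$. On any smaller concentric disk, there is a norm-preserving isomorphism $\operatorname{gr}V\cong\operatorname{gr}V'$, and every such isomorphism is induced by a flat isometry.*

*Proof.* Suppose there are $s$ clusters over $x_0=0$, and write $\lambda_i=y_i\,dx$. On a small circle, the argument of each $x(y_i-y_j)$ is strictly increasing.

Since $\Sigma_b$ is smooth, its discriminant vanishes to order $n-s$. The total winding of the $x(y_i-y_j)$ over all ordered pairs is therefore $n(n-1)+(n-s)=n^2-s$. So exactly $n^2-s$ triples $(x,i,j)$ on the circle have $x(y_i-y_j)\in\mathbb R_{>0}$. We call them *peaks*. Every local maximum of a function $\varphi_i-\varphi_j$ on the closed disk is a peak.

Choose the circle to avoid the negligible sets, and give $\operatorname{Hom}(V,V')$ the supremum norm over the closed disk. To an element $a$ of norm at most $1$, associate two kinds of data:

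- the reduction of its diagonal entries, which on each cluster is a flat section of a rank one local system over the residue field;
- the reduction of its $(i,j)$ entry at each peak $(x,i,j)$.

If all these data vanish, then $\|a\|<1$ on the circle, and hence on the disk by Lemma 5.1. So the $n^2$-dimensional reduction of $\operatorname{Hom}(V,V')$ injects into a space of dimension at most $s+(n^2-s)$.

It follows that each cluster has a nonzero flat section, and that all choices of sections occur. An element with nonzero sections on all clusters is an isometry in the interior of the disk. ∎

Comparing $V$ with the models of Lemma 6.1, we see that it splits away from the branch points. The monodromy of $\operatorname{gr}V$ around a ramification point of index $k$ is $(-1)^{k-1}$. Indeed, the determinant of the model is flat, while its $k$ frame vectors are permuted cyclically.

Fix a square root of $K_C$. The square roots of $\partial_\lambda P_b\in H^0(\Sigma_b,p^*K_C^{n-1})$ form a $\{\pm1\}$-local system $\mathfrak s$ with these same local monodromies. Hence $\operatorname{gr}V\otimes\mathfrak s$ extends over $\Sigma_b$. Its holonomy is the *abelianization*
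$$\operatorname{ab}(V)\in\operatorname{Hom}\big(\Gamma_b,\mathbb K^\times/(1+\mathfrak m)\big).$$
We choose the holonomy convention so that $|\operatorname{ab}(V)^\gamma|=e^{-\operatorname{Re}Z_\gamma(b)}$.

An analytic map $\mathcal T(U)\to Y^{\rm an}$ is *admissible* if it sends every $\mathbb K$-point $z$ over every $b\in U$ to a local system having a harmonic norm of type $b$ and abelianization $z$ modulo $1+\mathfrak m$.

### 6.3 Gluing the local models

**Proposition 6.3.** *Every $c\in B_0$ has a neighborhood $U$ with an admissible map $\Phi_c:\mathcal T(U)\to Y^{\rm an}$.*

*Proof.* *Step 1: a cell decomposition.* We take as faces small round disks about the branch points of $\Sigma_c$, together with the triangles of a fine triangulation of their complement. We require:

> **(D)** For each vertex $v$ and each ordered pair of distinct sheets $(i,j)$ over $v$, there is an edge at $v$ on which $\varphi_i-\varphi_j$ attains its maximum only at $v$.

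To arrange this, start with a smooth triangulation of the complement of the disks. Include among its vertices all critical points of the $\varphi_i-\varphi_j$ on the boundary circles. Then subdivide repeatedly at midpoints.

At interior vertices, the edge directions positively span the tangent plane, uniformly in the subdivision. The forms $d(\varphi_i-\varphi_j)$ do not vanish on the complement of the disks. So (D) holds at these vertices once the mesh is fine.

At a boundary vertex, one of the two boundary edges descends, unless $v$ is a local minimum along the circle. At such a minimum, $x(y_i-y_j)<0$, by the monotonicity in the proof of Lemma 6.2. Then a short edge leaving the circle descends.

We also take all faces small enough for Lemma 6.2, and all edges short enough to have splitting frames along them.

*Step 2: an approximate gluing.* On each face $F$, let $V_F$ be the direct sum of the models of its clusters. Along each edge of $F$, fix a splitting frame. At a vertex, the two frames of $F$ differ by a matrix over $\mathbb C$ whose off-diagonal entries have norm $<1$.

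For an edge $e$ between faces $F$ and $F'$, consider gluing maps $V_F\to V_{F'}$ of the form
$$g_e(z,r)=(1+r_e)\operatorname{diag}\big(c_{e,i}\,z^{\gamma_{e,i}}\big),\qquad c_{e,i}\in\mathbb C^\times,\quad\gamma_{e,i}\in\Gamma .$$
Choose the monomials so that, together with the diagonal parts of the frame changes, they define the rank one local system $z\otimes\mathfrak s$. This is possible because the local monodromies agree.

For $z$ over $b$, we have $|z^\gamma|=e^{-\operatorname{Re}Z_\gamma(b)}$. We can therefore rescale the norm on each cluster by a constant, continuous in $b$, so that every $g_e(z,0)$ is an isometry along $e$. We measure $r_e$ by its supremum norm on $e$.

Let $H_v(z,r)$ be the holonomy of the gluing maps around the vertex $v$, measured by its norm at $v$. Then $\|H_v(z,0)-1\|<1$, uniformly for $z$ over $c$.

*Step 3: correction.* Let $n_0,n_1,n_2$ be the numbers of vertices, edges and faces. We restrict $r$ to a coordinate subspace $R$ with the following entries:

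- for each $(v,i,j)$, the $(i,j)$ entry on an edge supplied by (D);
- the diagonal entries along a spanning tree of the preimage of the $1$-skeleton in $\Sigma_c$.

These entries are distinct, and $\dim R=n^2n_0-1$.

Let $\mathcal H(z,r)$ consist of all entries of all $H_v-1$, except one diagonal entry at one vertex. Since $\prod_v\det H_v=1$, the equation $\mathcal H=0$ implies $H_v=1$ for every $v$.

Over $c$, write
$$\mathcal H(z,r)=\mathcal H(z,0)+A(z)r+A'(z)r+(\text{terms of degree}\ge2\text{ in }r).$$
Here $A$ keeps only the diagonal parts of the frame changes, and it counts each off-diagonal variable only at the vertex for which it was chosen. Its off-diagonal block is a diagonal matrix of monomials. Its diagonal block is the incidence matrix of a tree with one row removed. So $A$ is an isometry, and $A^{-1}$ has Laurent polynomial entries.

By (D) and Step 2, both $\|\mathcal H(z,0)\|$ and $\|A'\|$ are at most some $\rho<1$. The remaining coefficients have norm at most $1$. Fix $\rho<\rho'<1$. All coefficients are Laurent polynomials in $z$ over $\mathbb C$, and their bounds vary continuously with $b$. Hence, for $b$ in a neighborhood $U$ of $c$, the map
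$$r\mapsto r-A^{-1}\mathcal H(z,r)$$
is a contraction of the ball $\|r\|\le\rho'$.

Its fixed point $r(z)$ is a uniform limit of Laurent polynomials, so it is analytic on $\mathcal T(U)$. Over $c$, it is the only solution of norm $<1$.

The maps $g_e(z,r(z))$ glue the $V_F$ into a local system $V(z)$. Near a point of the $1$-skeleton, the frames of the adjacent faces differ by diagonal isometries up to terms of norm $<1$. So the norms glue to a harmonic norm of type $b$, whose abelianization is $z$ modulo $1+\mathfrak m$. ∎

### 6.4 Admissible maps are charts

**Proposition 6.4.** *Every admissible map is an isomorphism $\mathcal T(U)\cong f^{-1}(U)$. The admissible maps form an $\mathcal A$-torsor $\mathcal P_B$ on $B_0$.*

*Proof.* We first study $\Phi_c$ along the fiber over $c$. Fix a $\mathbb K$-point $z$ of that fiber, and put $g=g(z,r(z))$.

Let $\mathcal C^0\subset\bigoplus_F\operatorname{End}V_F$ be the hyperplane on which one chosen diagonal entry on one triangle vanishes. Let $\mathcal C^1=\bigoplus_e\operatorname{Hom}(V_F,V_{F'})$. Use supremum norms over faces and edges. After choosing a basis of $\Gamma$, define on the open unit ball of $\mathcal C^0\oplus\mathbb K^{2N}\oplus R$ the map
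$$\Psi(a,t,r')_e=(1+a_{F'})\;g_e\big(z(1+t),\,r(z)+r'\big)\;(1+a_F)^{-1}.$$

*Step 1: $\Psi$ is a bijection onto the open unit ball about $g$ in $\mathcal C^1$.* The dimensions agree, because
$$(n^2n_2-1)+2N+(n^2n_0-1)=n^2n_1 .$$
The Taylor coefficients of $\Psi$ have norm at most $1$. By the contraction principle, it suffices to show that its linear part $L$ is an isometry. Up to smaller terms,
$$L(a,t,r')_e=a_{F'}g_e-g_ea_F+(t_e+r'_e)g_e ,$$
where the diagonal matrices $t_e$ form a cocycle representing $t\in H^1(\Sigma_c)$. Suppose that $\|(a,t,r')\|=1$ and $\|L(a,t,r')\|<1$.

Apply the differential of the vertex holonomies. It kills the terms in $a$, and it sends the term in $t$ to something of norm $<1$. Therefore $\|Ar'\|<1$, and so $\|r'\|<1$.

Next, suppose an off-diagonal $(i,j)$ entry of some $a_F$ has norm $1$ at a point $x\in\partial F$. The edge relations give the same statement for every face containing $x$. On each of these faces, that entry has norm at most $1$. So $\varphi_i-\varphi_j$ has a local maximum at $x$, which is impossible.

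Thus $a_F$ is diagonal along $\partial F$ up to smaller terms. Its diagonal entries reduce to a constant on the boundary circle of each cluster. Subtracting these constants and applying Lemma 5.1, we find that $a_F$ is scalar on each cluster up to an error of norm $<1$.

The edge relations now say that the reduction of $(t_e)$ is a coboundary on $\Sigma_c$. Hence $\|t\|<1$. Since $\Sigma_c$ is connected, all the scalars then have the same reduction, and this is zero by the definition of $\mathcal C^0$. So $\|a\|<1$, a contradiction.

*Step 2: the fiber over $c$ maps onto $f^{-1}(c)$.* Let $V$ have type $c$, and choose $z$ lifting $\operatorname{ab}(V)$. Fix a norm-preserving isomorphism $\operatorname{gr}V\cong\operatorname{gr}V(z)$, and realize it by isometries on the faces, using Lemma 6.2. Then $V$ is given by gluing maps $g'$ with $\|g'-g\|<1$.

By Step 1, $g'=\Psi(a,t,r')$. Since $g'$ has trivial vertex holonomies, $r(z)+r'=r(z(1+t))$. Thus $V\cong V(z(1+t))$.

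*Step 3: $\Phi_c$ is injective on the $\mathbb K$-points of this fiber.* The local systems $V(z)$ are irreducible. So $\Phi_c(z')=\Phi_c(z)$ gives an isomorphism $h:V(z')\to V(z)$. By Lemma 5.1, its norm is constant, and we scale it to $1$.

The off-diagonal entries of $h$ have norm $<1$. Its diagonal reduction is therefore a nonzero flat section on a connected surface, hence an isomorphism. Thus $z'=z(1+t)$ with $\|t\|<1$.

Rescale $h$ so that its reduction is the identity. Lemma 5.1 then gives $h_F=1+a_F$ with $\|a_F\|<1$, and a further rescaling puts $a$ in $\mathcal C^0$. Now $\Psi(a,t,r(z')-r(z))=g$, so $t=0$.

*Step 4: conclusion.* At an irreducible $V$, the variety $Y$ is smooth with tangent space $H^1(C,\operatorname{End}V)$, of dimension $2N$. The injectivity of $L$ shows that $d\Phi_c$ is injective. So $\Phi_c$ is étale along the fiber over $c$.

Step 3 holds for every $\mathbb K$, so the induced extensions of completed residue fields are trivial. Hence $\Phi_c$ is a local isomorphism at the points of this fiber [Be, §3.4]. Being injective on this compact fiber, it is an open immersion on a neighborhood of it.

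Now let $\Phi$ be any admissible map on $\mathcal T(U)$, and let $c\in U$. By Step 2 and compactness, $\Phi_c^{-1}\Phi$ is defined near the fiber over $c$. It preserves types and abelianizations, the latter by the argument of Step 3. So it belongs to $\mathcal A_c$.

Thus $\Phi$ is a local isomorphism, and it maps the fiber over each $c\in U$ bijectively onto $f^{-1}(c)$. Both claims follow. ∎

### 6.5 The charts near a nodal curve

**Proposition 6.5.** *The torsor $\mathcal P_B$ is standard along $\Delta$.*

*Proof.* Fix $c\in\Delta^{\rm nod}$.

*Step 1: a model at the node.* In (2.3), the term $\lambda_0$ only rescales norms, so we omit it. Consider the foliation of the $x$-plane by the level curves of $\operatorname{Re}\int\sqrt{x^2-a}\,dx$. It has four half-plane domains, which we number $1,2,3,4$ cyclically. Its leaf space is a metric tree with four ends and an inner edge of length $|\operatorname{Re}Z_\delta|/2$.

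The inner edge separates $\{1,2\}$ from $\{3,4\}$, or $\{2,3\}$ from $\{4,1\}$, according to the sign of $\operatorname{Re}Z_\delta$. If $\operatorname{Re}Z_\delta=0$ and $a\ne0$, a leaf joins the two zeros. This leaf borders the domains $1,3$ on one of the two slits, and the domains $2,4$ on the other. Choose the numbering so that only the first case occurs in $W^+$.

Take the four vectors
$$e_1=(1,0),\qquad e_2=(1,1),\qquad e_3=(0,1),\qquad e_4=(1,-w).$$
Norms on $\mathbb K^2$ with $\|e_1\wedge e_3\|=1$ form an $\mathbb R$-tree, and these vectors give four of its ends. The rays toward $e_2$ and $e_4$ leave the line from $e_1$ to $e_3$ at signed distance $\frac12\log|w|$ from each other.

Suppose $|w|=|z^{\delta'}|$, where $\delta'=\pm\delta$ with a fixed sign determined by the numbering. Then the leaf space maps to this tree, sending the $k$-th end to $e_k$. The map is isometric on the line between any two consecutive ends and on the line between the ends $1,3$. When $\operatorname{Re}Z_\delta\ne0$, it is an isometric embedding. For $b\in W^+$, a short transversal to the foliation therefore maps isometrically into an apartment. We obtain a harmonic norm with slopes $\pm\sqrt{x^2-a}\,dx$.

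Fix a small circle about the node. For small $a$, each sufficiently short arc of it has a splitting frame $(e_k,e_{k+1})$. The determinants of consecutive pairs are monomials in $w$. So the frame changes have Laurent polynomial entries and monomial diagonals. Their off-diagonal entries have norm $<1$ even at $a=0$, since inside the $k$-th domain the vector $e_k$ is strictly smaller than its two neighbors.

The nodal cluster of $\Sigma_b$ is an annulus. The vectors $e_1,e_3$ frame the sheet along one of its boundary circles, and $e_2,e_4$ frame the sheet along the other. The holonomy of the model's $\operatorname{gr}$ around either circle is $-w^{\pm1}$.

There is also a path from domain $1$ to domain $3$, transverse to the foliation, along which $(e_1,e_3)$ is a splitting frame. A lift of this path crosses the annulus. Thus all parallel transports in $\operatorname{gr}$ between boundary frames are monomials in $w$.

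*Step 2: charts on the slit domains.* Taking $w=\pm z^{\delta'}$, we can therefore choose monomial gluing maps with abelianization $z$, as in Proposition 6.3. The rest of that proof applies at the nodal point $c$, for three reasons:

- The construction of (D) is unchanged, since the arguments of the $x(y_i-y_j)$ still increase along small circles.
- The preimage of the $1$-skeleton is connected, since $\Sigma_c$ is irreducible.
- The norms of all frame vectors and monomials extend continuously from $W^+$ to $c$.

After shrinking $W$, we get an admissible map $\Phi^+$ on $\mathcal T(W^+)$.

Shifting all indices by one gives an admissible map $\Phi^-$ on $\mathcal T(W^-)$, built with the same cells and the same subspace $R$. Its model can be written in the same space $\mathbb K^2$, using
$$e_2'=e_2,\qquad e_4'=-e_4,\qquad e_3'=e_2'+e_4'=(1+w)e_3,\qquad e_1'=e_2'-w^{-1}e_4'=(1+w^{-1})e_1 .$$
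When $\operatorname{Re}Z_\delta\ne0$, the two models have the same norms up to a constant. Their frames differ by monomials on one boundary circle of the annulus, and by $1+w$ times monomials on the other.

Such a diagonal change of frames preserves $R$, its norm, and the vertex equations. By uniqueness of the fixed point, $\Phi^+=\Phi^-\circ h$ on both halves of $W^+\cap W^-$, where $h$ is a single birational map of the form
$$h^*z^\gamma=(\text{monomial})\cdot(1+\varsigma z^\delta)^{k'(\gamma)},\qquad\varsigma\in\{\pm1\}.$$

Both charts are admissible, so $h$ belongs to $\mathcal A$ on both halves. On $\operatorname{Re}Z_\delta>0$, this forces the monomial to be $z^\gamma$. On $\operatorname{Re}Z_\delta<0$, it then forces $k'=k$ and $\varsigma^{k(\gamma)}=1$ for all $\gamma$. Since $k$ is surjective, $\varsigma=1$. So $h$ is exactly (3.1).

*Step 3: a uniform energy gap.* Cover $S^1\cdot c$ by finitely many neighborhoods $W_i$ with charts $\Phi_i^\pm$. Let $c'\in\Delta\cap W_i\cap W_j$. On a connected slit neighborhood $W'^+$ of $c'$, the charts $\Phi_i^+$ and $\Phi_j^+$ differ by a section $h$ of $\mathcal A$. We claim that $h\in\mathcal A^\epsilon$ near $c'$ for some $\epsilon>0$.

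For $0\ne\mu\in\Gamma\otimes\mathbb R$, we have
$$Z_\mu=\pm\frac{k(\mu)}{2\pi i}Z_\delta\log Z_\delta+(\text{a holomorphic function on }W').$$
The function $\operatorname{Re}Z_\mu-\operatorname{Re}Z_\mu(c')$ takes both signs on $W'^+$. If $k(\mu)\ne0$, this follows from the logarithmic term. If $k(\mu)=0$, it follows from the open mapping theorem.

So $\operatorname{Re}Z(c')$ lies in the interior of the convex hull of $\operatorname{Re}Z(W'^+)$. Each charge $\mu$ of $h$ has positive energy throughout $W'^+$. Hence $\operatorname{Re}Z_\mu(c')\ge\rho\|\mu\|$ for some fixed $\rho>0$. The claim follows by continuity of $\operatorname{Re}Z$ at $c'$.

The same argument applies to the $-$ charts. After shrinking the $W_i$, compactness gives a single $\epsilon$ near the whole orbit. Modulo $\mathcal A^\epsilon$, charts of equal sign then agree, and charts of opposite sign differ by (3.1). ∎

## 7. Proof of the main theorem

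### 7.1 The case of $GL_n$

Let $f$ be the map of Proposition 5.4, composed with the proper surjection $Y_\Lambda^{\rm an}\to Y^{\rm an}$. By Proposition 6.4, its restriction over $B_0$ is the twist of $\mathcal T$ by $\mathcal P_B$, with scalars extended to $\Lambda$. This proves (2). The image of $f$ is closed and contains $B_0$, so $f$ is surjective.

By Propositions 3.2 and 6.5, both $\mathcal P_A$ and $\mathcal P_B$ are standard along $\Delta$. Theorem 4.1 gives $\mathcal P_A\cong\mathcal P_B$, which proves (3).

If a point of $\Delta$ were smooth for $f$, the integral affine structure would extend over a neighborhood of it. That neighborhood meets $\Delta^{\rm nod}$, around which the monodromy is nontrivial. This contradiction proves (1). ∎

### 7.2 The dual pair $SL_n$ and $PGL_n$

We now use primes for the objects attached to $SL_n$, and keep the unprimed notation for $GL_n$. Translation of spectral curves gives $B\cong B'\times H^0(C,K_C)$. Put
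$$\Gamma'=\ker\big(p_*:\Gamma\to H_1(C;\mathbb Z)\big),\qquad\mathbb T=\operatorname{Hom}(\pi_1C,\mathbb G_m),\qquad Y'=Y/\mathbb T .$$

Let $\widetilde\Sigma$ be the normalization of a smooth or one-nodal spectral curve $\Sigma$. We claim that $H_1(\widetilde\Sigma)\to H_1(C)$ is onto. Otherwise $\widetilde\Sigma\to C$ factors through a cyclic étale cover of degree $l>1$. The pullback of $\Sigma$ to that cover has $l$ components and at most $l$ nodes. But two of its components meet in $(n/l)^2\,l\,(2g-2)>l$ points, a contradiction.

*The A-side.* By the claim, the norm map on the Jacobian of $\widetilde\Sigma$ has connected fibers. So the smooth fibers of $X'$ are tori with first homology $\Gamma'$, and the singular locus of a nodal fiber is one orbit. This orbit is of focus-focus type, because $X'\times T^*\mathrm{Jac}(C)\to X$ is a finite étale map compatible with the integrable systems.

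The facts of §2.1 hold for $X'$, with the periods $Z|_{\Gamma'}$. Sections 3 and 4 therefore apply unchanged. In particular, the family Floer torsor $\mathcal P_A'$ is standard along $\Delta'$.

*The B-side.* Tensoring by a rank one local system translates the type by a holomorphic $1$-form. So $f$ descends to $f':Y'^{\rm an}\to B'$. This map is continuous and proper, because the trivial-determinant locus of $Y$ maps finitely onto $Y'$ and is mapped to $B'$ by $f$.

The charts of §6.3 and §6.5 satisfy
$$V(z\cdot p^*\chi)\cong V(z)\otimes\chi .$$
Indeed, the two sets of monomial gluing maps differ by rescaling the clusters. Such a rescaling preserves $R$ and the vertex equations, so it matches their unique small solutions.

Each chart therefore extends to a $\mathbb T^{\rm an}$-equivariant chart over a set $U'\times H^0(C,K_C)$. Since $\Gamma/\Gamma'=H_1(C;\mathbb Z)$, the group $\mathbb T$ acts freely on $\operatorname{Hom}(\Gamma,\mathbb G_m)$, with quotient $\operatorname{Hom}(\Gamma',\mathbb G_m)$. Passing to quotients gives charts $\mathcal T'(U')\cong f'^{-1}(U')$.

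The transitions between the equivariant charts commute with $\mathbb T^{\rm an}$, so their charges lie in $\Gamma'$. They define an $\mathcal A'$-torsor $\mathcal P'_B$. Since $\delta\in\Gamma'$, both (3.1) and the energy gap of §6.5 descend. Hence $\mathcal P_B'$ is standard along $\Delta'$.

Theorem 4.1 gives $\mathcal P'_A\cong\mathcal P'_B$. The remaining assertions follow as in §7.1. This completes the proof of Theorem 1.2. ∎
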